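# From Liouville integrability to algebraic integrability

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** Kostant and Wallach showed that the generic complex Liouville tori of the Gelfand–Zeitlin system are orbits of an algebraic group. We show that an algebraic group is present for a general reason. Let $H$ be a Hamiltonian of degree at most two on the dual of an algebraic Lie algebra, or an invariant such Hamiltonian on the cotangent bundle of a homogeneous space. Assume that $H$ has a complete set of commuting polynomial integrals whose leading forms have independent differentials outside codimension two. Then, modulo the flows of the linear integrals, the flow of $H$ is the pull-back of a translation flow on a commutative algebraic group under an unramified map. No Lax pair is assumed. When there are no linear integrals, the general solution is algebraic over abelian functions and every solution is finitely branched. There is a parallel theorem for potentials of degree at most four in any dimension. The proof computes the $p$-th power of the Hamiltonian vector field modulo $p$ and applies an algebraicity theorem of Bost.

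## 0. Introduction

**0.1.** Let $G$ be a connected complex linear algebraic group with Lie algebra $\mathfrak g$. The ring $\mathcal O(\mathfrak g^*)$ is a Poisson algebra, and we write $\xi_f$ for the Hamiltonian vector field of $f$. A family of algebraically independent Poisson commuting polynomials has at most $(\dim\mathfrak g+\operatorname{ind}\mathfrak g)/2$ members. It is *complete* if this number is attained.

For $\mathfrak g=M(n)$ the Gelfand–Zeitlin polynomials form a complete family. Kostant and Wallach [KW1], [KW2] found that the geometry of this family is algebraic. On a Galois covering of a Zariski open set, the level sets are the orbits of an algebraic torus, and the Hamiltonian flows are translations of this torus.

The same thing happens, with abelian varieties in place of tori, for the tops of Euler and Kovalevskaya [Ko] and for many later systems (see [AMV]). In each case the group comes from a special structure, usually a Lax pair or a separation of variables. Liouville's theorem does not supply it: the Hamiltonian $y^2-q^5$ is integrable, but its level curves have genus two.

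The relation between having enough integrals and being solvable by abelian functions is a question that goes back to Kovalevskaya (see [Au]). We answer it for quadratic Hamiltonians, under a codimension two condition on the integrals.

**0.2.** Call polynomials $F_1,\dots,F_m$ on a vector space a *regular family* if the differentials of their leading forms are linearly independent outside a closed set of codimension at least two. For homogeneous $F_j$ this says that the critical set of $F=(F_1,\dots,F_m)$ contains no hypersurface. It is the condition normally used to prove that a Poisson commutative algebra is maximal [PPY], [PY]. It holds for the Gelfand–Zeitlin family and for the argument shift families of reductive Lie algebras with regular shift.

Given a complete family, call $x\in\mathfrak g^*$ *strongly regular* if its coadjoint orbit has maximal dimension and the $dF_j$ are independent at $x$. A *level variety* is an irreducible component of a fiber of $F$ on the strongly regular set.

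By an *abelian function* of $t$ we mean a meromorphic function $f(a+\exp tu)$, where $f$ is a rational function on a connected commutative algebraic group $A$, $a\in A$ and $u\in\operatorname{Lie}A$. Thus degenerate abelian functions, such as exponentials, are included.

**0.3.** In §1 we extend a theorem of Bost, for commutative groups, from number fields to $\mathbb C$. In §2 we deduce a criterion. Let $v$ be one of a transitive family of commuting vector fields. Then $v$ comes from a translation flow on an algebraic group exactly when, modulo almost all primes $p$, the derivation $v^p$ is a *constant* linear combination of the members of the family.

In §§3 and 4 we verify this criterion. The coefficients of $\xi_H^p$ are first integrals modulo $p$. In characteristic $p$ there are many new first integrals, since every $p$-th power is one. However, for a regular family there are none of degree less than $p$. When $H$ is quadratic, the coefficients that matter have degree at most $p-1$. Theorem 4.4, Proposition 2.4 and Theorem 6.1 together give the following.

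**Theorem 0.1.** *Let $H\in\mathcal O(\mathfrak g^*)$ have degree at most two, and assume that $H$ Poisson commutes with a complete regular family $F_1,\dots,F_m$. Let $\mathfrak d$ be the span of those $\xi_{F_j}$ for which $\deg F_j=1$. Then for every level variety $L$ there are a connected commutative algebraic group $A$ and a morphism*
$$\psi:L\to A \tag{0.1}$$
*such that the kernel of $d\psi$ is spanned by $\mathfrak d$ at every point, and $\psi$ carries $\xi_H$ to an invariant vector field. If $\mathfrak d=0$, then in addition:*

(1) *the coordinates of every trajectory in $L$ are algebraic over the abelian functions of time;*

(2) *if $L$ contains a Zariski dense trajectory, then $\psi$ can be chosen étale, and it then carries every $\xi_{F_j}$ to an invariant vector field;*

(3) *there is an integer $e$ such that every solution of $\dot x=\xi_H(x)$ has at most $e$ branches in complex time.*

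Theorem 4.3 gives the same conclusion on $T^*(G/K)$ for any closed subgroup $K$. It therefore applies to the geodesics of an invariant metric, and not only to their Euler equations. In §5 we treat weighted polynomial systems, including potentials of degree at most four. In §6 we deduce that the Kovalevskaya exponents are rational.

**0.4.** The examples in §6 show that regularity cannot be dropped, that the linear integrals must be factored out, and that the linearizing map need not be injective. We do not know whether regularity can be dropped for positive definite metrics on compact groups. For the Gelfand–Zeitlin system itself the explicit results of [KW2] are sharper than Theorem 0.1.

Adler and van Moerbeke [AM] and Haine [H] classified geodesic flows on $SO(4)$ and $SO(n)$ under the *assumption* of algebraic integrability. Yoshida [Y] initiated the study of Kovalevskaya exponents as obstructions to first integrals. We know of no earlier theorem which derives an algebraic group from the polynomial integrals of a general Euler equation.

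The deep input here is Bost's theorem [Bo], which builds on work of the Chudnovskys and André (see [CL]). Proposition 2.1 is due to Faltings and Wüstholz [FW]. Proposition 3.2 is a bounded degree variant of results of Skryabin [S] and of Panyushev, Premet and Yakimova [PPY]. The $p$-th powers of Hamiltonian vector fields are studied in [BK], and an arithmetic treatment of the Euler top is given in [BP].

## 1. Algebraic subgroups and $p$-th powers

**1.1.** Any finite collection of complex varieties, morphisms and vector fields is defined over a finitely generated subring $S\subset\mathbb C$. The quotient $\kappa$ of $S$ by a maximal ideal is a finite field, whose characteristic we always denote by $p$. A statement holds *in almost all reductions* if $S$ can be chosen so that it holds for every maximal ideal.

The statements we use are stable under extension of $\kappa$. Hence we may enlarge $S$, and in particular invert finitely many of its nonzero elements. Smoothness, geometric irreducibility, dimensions of closed sets and leading forms of polynomials are preserved in almost all reductions. So is the linear independence of finitely many functions or 1-forms. We use the same letter for an object and its reduction.

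In characteristic $p$ the $p$-th power $X^p$ of a derivation is a derivation. On the Lie algebra of an algebraic group this operation is written $u\mapsto u^{[p]}$. It is additive when the group is commutative.

**Theorem 1.1** (Bost [Bo, §2.3]; see also [CL, §2]). *Let $\mathcal G$ be an algebraic group over a number field and let $\mathfrak h$ be a Lie subalgebra of $\operatorname{Lie}\mathcal G$. If the reduction of $\mathfrak h$ at all but finitely many primes is closed under $[p]$, then $\mathfrak h$ is the Lie algebra of an algebraic subgroup.*

**1.2.** Our level varieties depend on transcendental parameters, so we need the following extension.

**Proposition 1.2.** *Let $A$ be a connected commutative algebraic group over $\mathbb C$, with Lie algebra $\mathfrak a$. Let $\mathfrak w\subset\mathfrak a$ be a subspace which is closed under $[p]$ in almost all reductions. Then $\mathfrak w$ is the Lie algebra of an algebraic subgroup of $A$.*

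**Proof.** Write $A$ as an extension
$$0\to U\times T\to A\to B\to 0 \tag{1.1}$$
where $U$ is a vector group, $T$ is a torus and $B$ is an abelian variety. Choose $S$ smooth over $\mathbb Z$, so that (1.1) extends to a sequence of quasi-projective smooth group schemes of the same kinds over $S$. We may assume that $\mathfrak w$ extends to a free direct summand of $\mathfrak a$, and that its intersections with $\operatorname{Lie}U$ and $\operatorname{Lie}(U\times T)$ have the same dimensions in all fibers. The ring $S/pS$ is reduced and finitely generated. Hence $\mathfrak w$ is closed under $[p]$ over $S/pS$ itself.

Let $\Sigma$ be the connected component of the complex manifold $\operatorname{Hom}(S,\mathbb C)$ which contains the inclusion $\iota$. The kernels of the exponential maps of the fibers form a local system $\Lambda\subset\mathfrak a$ on $\Sigma$. Choose $\sigma\in\Sigma$ with values in a number field $E\subset\mathbb C$. Let $\mathfrak m$ be the kernel of $S\otimes E\to E$, and put $O_r=(S\otimes E)/\mathfrak m^{r+1}$. Then $O_r\otimes_E\mathbb C$ is the algebra of $r$-jets of functions on $\Sigma$ at $\sigma$.

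Let $A_r$ be the Weil restriction of $A\otimes_SO_r$ to $E$. This is a commutative algebraic group with Lie algebra $\mathfrak a\otimes_SO_r$, and the kernel of $A_r\to A_0$ is a vector group. In its reductions the operation $[p]$ is obtained from that of $\mathfrak a$ by extension of scalars. Thus Theorem 1.1 applies to $\mathfrak w\otimes_SO_r$ and gives a connected subgroup $W_r\subset A_r$.

The map $W_r\to W_0$ is surjective with unipotent kernel. So it induces an isomorphism of fundamental groups, as does $A_r\to A_0$. The kernel of the exponential map of $A_r$ consists of the $r$-jets of local sections of $\Lambda$. It follows that if $\gamma\in\Lambda_\sigma\cap\mathfrak w_\sigma$, then the local section of $\Lambda$ through $\gamma$ lies in $\mathfrak w$ to order $r$. Since $r$ is arbitrary, it lies in $\mathfrak w$. Continuing $\Lambda_\sigma\cap\mathfrak w_\sigma$ along a path from $\sigma$ to $\iota$, we obtain a subgroup $\Gamma\subset\Lambda_\iota\cap\mathfrak w_\iota$.

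Let $a,b,c$ be the dimensions of the vector, toric and abelian parts of $W_0$. From now on we work at $\iota$. By our choice of $S$,
$$\dim(\mathfrak w\cap\operatorname{Lie}U)=a,\qquad \dim(\mathfrak w\cap\operatorname{Lie}(U\times T))=a+b,\qquad \dim\mathfrak w=a+b+c.$$
Also $\Gamma\cap\operatorname{Lie}T$ has rank $b$, and the image of $\Gamma$ in the period lattice of $B$ has rank $2c$.

Now $\mathfrak w\cap\operatorname{Lie}U$ is the Lie algebra of a vector subgroup, and $\Gamma\cap\operatorname{Lie}T$ spans the Lie algebra of a subtorus. By dimension, their product $W'$ has Lie algebra $\mathfrak w\cap\operatorname{Lie}(U\times T)$. The $c$-dimensional space $\mathfrak w/\operatorname{Lie}W'$ embeds in $\operatorname{Lie}B$, and the image of $\Gamma$ in it is discrete of rank $2c$. Hence $\exp(\mathfrak w)/W'$ is a compact complex subgroup of $A/W'$. It is algebraic by Chow's theorem, and its inverse image in $A$ is the required subgroup. QED

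## 2. The group attached to a family of commuting vector fields

**2.1.** In this section $L$ is a smooth connected complex variety. We include a proof of the following result of [FW].

**Proposition 2.1.** *Let $\alpha_1,\dots,\alpha_k$ be closed regular 1-forms on $L$. Then there is a morphism $\psi$ from $L$ to a connected commutative algebraic group such that each $\alpha_i$ is the pull-back of an invariant form.*

**Proof.** The quasi-Albanese map $L\to J$, where $J$ is a semi-abelian variety, induces an isomorphism on $H^1(\,\cdot\,,\mathbb C)$ (see [I]). Let $J^\natural$ be the universal vector extension of $J$, with kernel $U$. Every class in $H^1(J^\natural,\mathbb C)=H^1(J,\mathbb C)$ is represented by an invariant form. By the algebraic de Rham theorem, on $L^\natural=L\times_JJ^\natural$ we may therefore write
$$\alpha_i=\gamma_i+dP_i,$$
with $\gamma_i$ an invariant form on $J^\natural$ and $P_i\in\mathcal O(L^\natural)$.

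Since $\alpha_i$ comes from $L$, one has $P_i(y+u)=P_i(y)-\gamma_i(u)$ for $u\in U$. Embed $U$ in $J^\natural\times\mathbb C^k$ by $u\mapsto(u,-\gamma_1(u),\dots,-\gamma_k(u))$. The map $L^\natural\to J^\natural\times\mathbb C^k$ given by the projection and the $P_i$ is then $U$-equivariant. It descends to a map $\psi:L\to(J^\natural\times\mathbb C^k)/U$. If $z_i$ are the coordinates of $\mathbb C^k$, the forms $\gamma_i+dz_i$ descend to the required invariant forms. QED

Let $\psi:L\to A$ be a morphism to a smooth commutative group, and let $X$ be a vector field on $L$. Trivializing the tangent bundle of $A$, we regard $d\psi(X)$ as an element $\psi_*X$ of $\mathcal O(L)\otimes\mathfrak a$. The next lemma is a form of Cartier's identity.

**Lemma 2.2.** *In characteristic $p$, if $\psi_*X=\sum f_j\otimes u_j$, then*
$$\psi_*(X^p)=\sum X^{p-1}(f_j)\otimes u_j+\sum f_j^p\otimes u_j^{[p]}. \tag{2.1}$$

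**Proof.** The vector field $X+\sum f_ju_j$ on $L\times A$ is tangent to the graph of $\psi$. Hence so is its $p$-th power. The vector fields in $\mathcal O(L)\otimes\mathfrak a$ commute with one another and are normalized by $X$. So by Jacobson's formula this $p$-th power is $X^p+\sum X^{p-1}(f_j)u_j+\sum f_j^pu_j^{[p]}$. QED

**2.2.** Let $\mathfrak x$ be a vector space of commuting regular vector fields on $L$ which spans every tangent space. An element of $\mathfrak x$ which vanishes at a point vanishes near that point, being invariant under the local flows, and hence is zero. Thus $\mathfrak x$ trivializes the tangent bundle.

Fix a subspace $\mathfrak d\subset\mathfrak x$ and put $\mathcal D=\mathcal O(L)\mathfrak d$. Let $\alpha$ be the $\mathfrak x/\mathfrak d$-valued 1-form which sends $X\in\mathfrak x$ to its class. It is closed because $\mathfrak x$ is commutative, and its kernel is $\mathcal D$.

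Let $v\in\mathfrak x$. A *linearization of $v$ modulo $\mathfrak d$* is a morphism $\psi:L\to A$ to a connected commutative algebraic group such that

(a) $\psi_*v$ is constant, and $\psi_*X=0$ for $X\in\mathfrak d$;

(b) $\alpha=\psi^*\beta$ for an invariant form $\beta$, that is, for a linear map $\beta:\mathfrak a\to\mathfrak x/\mathfrak d$.

These conditions imply that the kernel of $d\psi$ is spanned by $\mathfrak d$ at every point.

**Theorem 2.3.** *The vector field $v$ has a linearization modulo $\mathfrak d$ if and only if, in almost all reductions,*
$$v^p\in\mathfrak x+\mathcal D\qquad\text{and}\qquad X^p\in\mathcal D\ \text{ for all } X\in\mathfrak d. \tag{2.2}$$

**Proof.** If $\psi$ is a linearization, then (2.1) shows that $\alpha(v^p)$ is constant and that $\alpha(X^p)=0$ for $X\in\mathfrak d$. This is (2.2).

Conversely assume (2.2). By Proposition 2.1 there is a morphism $\psi:L\to A$ satisfying (b). Let $X_1,\dots,X_r$ be a basis of $\mathfrak d$. Write
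$$\psi_*v=1\otimes u_0+\sum_{j\ge1} f_j\otimes u_j,\qquad \psi_*X_i=\sum_j f_{ij}\otimes u_{ij}, \tag{2.3}$$
where $1,f_1,f_2,\dots$ are linearly independent, and so are $f_{i1},f_{i2},\dots$ for each $i$. Let $\mathfrak w$ be the span of the $u_j$, $j\geq1$, and all the $u_{ij}$. Since $\alpha(v)$ is constant and $\alpha(X_i)=0$, one has
$$\beta(\mathfrak w)=0. \tag{2.4}$$

We claim that $\mathfrak w$ is closed under $[p]$ in almost all reductions. Let $Q\subset\mathcal O(L)$ be a finite dimensional space containing $1$ such that $\psi_*\mathfrak x\subset Q\otimes\mathfrak a$. The map $d$ is injective on $Q/\mathbb C$. Hence, in almost all reductions,
$$\text{an element of } Q \text{ whose differential vanishes is constant.} \tag{2.5}$$
The linear independences in (2.3) also persist. They pass to $p$-th powers because $\kappa$ is perfect and $L$ is reduced.

Now compute modulo $\mathcal O(L)\otimes\mathfrak w$. Then $\psi_*\mathcal D\equiv0$. By (2.1) and (2.2),
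$$\sum_jf_{ij}^p\otimes u_{ij}^{[p]}\equiv 0,$$
so that $u_{ij}^{[p]}\in\mathfrak w$. In the same way, for some $X$ in the reduction of $\mathfrak x$,
$$1\otimes u_0^{[p]}+\sum_{j\ge 1} f_j^p\otimes u_j^{[p]}\equiv\psi_*X. \tag{2.6}$$
The left side of (2.6) has zero differential, and the right side lies in $Q\otimes(\mathfrak a/\mathfrak w)$. By (2.5) both sides are constant. Hence $u_j^{[p]}\in\mathfrak w$ for $j\ge1$. This proves the claim.

By Proposition 1.2, $\mathfrak w$ is the Lie algebra of an algebraic subgroup $W$. The composite $L\to A\to A/W$ satisfies (a) by the definition of $\mathfrak w$. It satisfies (b) by (2.4). QED

**2.3.** We record what a linearization says about trajectories.

**Proposition 2.4.** *Assume that $v$ has a linearization $\psi$ modulo $\mathfrak d$.*

(1) *Let $f\in\mathcal O(L)$ be annihilated by $\mathfrak d$, and let $y(t)$ be a trajectory of $v$. Then $f(y(t))$ is a root of a monic polynomial whose coefficients are abelian functions of $t$.*

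(2) *Assume that every rational function on $L$ annihilated by $v$ and $\mathfrak d$ is constant. Then $\psi$ can be chosen smooth, with $\dim A=\dim\mathfrak x/\mathfrak d$, and then $\psi_*X$ is constant for every $X\in\mathfrak x$.*

**Proof.** Put $u=\psi_*v$ and let $A'$ be the Zariski closure of $\exp\mathbb Cu$. Then
$$\psi(y(t))=\psi(y(0))+\exp tu. \tag{2.7}$$
The Zariski closure $Z$ of the trajectory is irreducible, and $\psi$ maps it dominantly to a coset of $A'$. A tangent vector to $Z$ annihilated by $d\psi$ is annihilated by $df$. Hence $f|Z$ is algebraic over the function field of this coset. Restricting its minimal polynomial to the trajectory gives (1).

Under the assumption of (2) the map $L\to A/A'$ is constant. After a translation we may thus replace $A$ by $A'$, and then $\psi$ is dominant. Its differential has constant rank $\dim\mathfrak x/\mathfrak d$. So $\psi$ is smooth and $\beta$ is bijective. But then $\psi_*X=\beta^{-1}\alpha(X)$ is constant. QED

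The assumption in (2) holds if some trajectory is Zariski dense. This is the case, for example, if $L$ is the complexification of a real Liouville torus with rationally independent frequencies.

## 3. First integrals of small degree in characteristic $p$

**3.1.** Let $\kappa$ be a perfect field and let $R=\kappa[x_1,\dots,x_N]$. Give the $x_i$ positive integer weights, and let $\delta$ be the least weight. Give $dx_i$ the weight of $x_i$, and $\partial/\partial x_i$ the opposite weight.

For a nonzero element $\eta$ of a graded free $R$-module, $\deg\eta$ denotes the largest degree of a nonzero homogeneous component, and $\bar\eta$ denotes that component. Call $\eta_1,\dots,\eta_l$ *regular* if $\bar\eta_1,\dots,\bar\eta_l$ are linearly independent outside a closed set of codimension at least two. Polynomials $F_j$ form a *regular family* if the forms $d\bar F_j$ have this independence property. In that case $d\bar F_j$ is the leading component of $dF_j$.

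**Lemma 3.1.** *Let $\eta_1,\dots,\eta_l$ be regular elements of a graded free module of finite rank. Suppose that an element $\eta$ of the module equals $\sum\phi_j\eta_j$, where the $\phi_j$ are rational functions. Then $\phi_j\in R$, and either $\phi_j=0$ or*
$$\deg\phi_j+\deg\eta_j\le\deg\eta. \tag{3.1}$$

**Proof.** Use a homogeneous basis. Each nonzero maximal minor of $(\bar\eta_j)$ is the leading form of the corresponding minor of $(\eta_j)$. If a nonconstant $f$ divided all maximal minors of $(\eta_j)$, then $\bar f$ would divide all those of $(\bar\eta_j)$, contrary to regularity. So the maximal minors of $(\eta_j)$ have no common factor.

By Cramer's rule the product of $\phi_j$ with each of these minors lies in $R$. Hence $\phi_j\in R$. Finally, the terms of highest degree in $\sum\phi_j\eta_j$ cannot cancel, since the $\bar\eta_j$ are independent. QED

**Proposition 3.2.** *Let $F_1,\dots,F_m$ be a regular family, and let $\phi\in R$ satisfy*
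$$d\phi\wedge dF_1\wedge\dots\wedge dF_m=0. \tag{3.2}$$
*If $\kappa$ has characteristic $p>0$, assume also that $\deg\phi<p\delta$. Then $\phi\in\kappa[F_1,\dots,F_m]$.*

**Proof.** We use induction on $\deg\phi$, the case of constants being clear. By Lemma 3.1, $d\phi=\sum\phi_j\,dF_j$, where $\phi_j\in R$ and $\deg\phi_j+\deg F_j\le\deg\phi$. Apply $d$ to this equation, and take the exterior product with all the $dF_i$, $i\neq j$. This shows that $\phi_j$ satisfies (3.2). By induction $\phi_j=P_j(F)$ for some $P_j\in\kappa[y_1,\dots,y_m]$.

Give $y_j$ the weight $\deg F_j$, which is at least $\delta$. The $\bar F_j$ have independent differentials and $\kappa$ is perfect, so they are algebraically independent. Hence substitution of $F$ for $y$ preserves degrees. It is also injective on differential forms. Thus $\theta=\sum P_j\,dy_j$ is closed and $\deg\theta\le\deg\phi$.

Now decompose $\theta=\sum_{r\ge1}\theta_r$ according to the ordinary grading, in which $y_j$ and $dy_j$ have degree one. Each $\theta_r$ is closed. If $\theta_r\ne0$ then $r\delta\le\deg\phi$, so $r$ is invertible in $\kappa$. By Euler's formula $\theta=dP$ for a polynomial $P$ with $\deg P\le\deg\phi$.

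Then $\phi-P(F)$ has zero differential. In characteristic zero it is constant. In characteristic $p$ it is a polynomial in the $x_i^p$ of degree less than $p\delta$, and so again it is constant. QED

## 4. Homogeneous spaces and the Euler equations

**4.1.** Let $K$ be a closed subgroup of $G$. Let $Y=T^*(G/K)$, with symplectic form $\omega$ and moment map $\mu:Y\to\mathfrak g^*$. We define $\xi_f$ by $\omega(\,\cdot\,,\xi_f)=df$. Let $V$ be the fiber of $Y$ over the base point.

A $G$-invariant regular function on $Y$ is determined by its restriction to $V$, which is a polynomial. The words "degree" and "regular family" will refer to these restrictions, all weights being $1$. The Hamiltonian vector field of an invariant function annihilates $\mu$.

Let $F_1,\dots,F_m$ be Poisson commuting invariant functions. Let $Y^\circ$ be the set of points at which the $\xi_{F_j}$ form a basis of
$$\ker d\mu\cap\ker dF. \tag{4.1}$$
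This set is Zariski open and $G$-stable. The family is called *complete* if $Y^\circ$ is not empty. This is the usual notion of integrability for invariant Hamiltonians.

The map $(\mu,F)$ has constant rank on $Y^\circ$. The components of its fibers there are the *level varieties* in $Y$. They are smooth, and their tangent spaces are spanned by the $\xi_{F_j}$.

From now on assume that the family is complete and regular. Let $H$ be an invariant function of degree at most two which commutes with the $F_j$.

**Lemma 4.1.** *The following holds over $\mathbb C$ and in almost all reductions. If $\phi\in\mathcal O(Y^\circ)$ is $G$-invariant and is annihilated by all the $\xi_{F_j}$, then $d\phi$ lies in the span of the $dF_j$ at every point of $Y^\circ$.*

**Proof.** The field $\xi_\phi$ annihilates $\mu$ and $F$. So it lies in (4.1), which is the span of the $\xi_{F_j}$. QED

Applying Lemma 4.1 and Proposition 3.2 over $\mathbb C$, we find that $H\in\mathbb C[F_1,\dots,F_m]$. Hence on each level variety $\xi_H$ is a constant linear combination of the $\xi_{F_j}$.

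**4.2.** The next proposition is the only place where the degree of $H$ is used.

**Proposition 4.2.** *In almost all reductions one has, on $Y^\circ$,*
$$\xi_H^p=\sum_{\deg F_j\ge2}P_j(F)\,\xi_{F_j}+\sum_{\deg F_j=1}\phi_j\,\xi_{F_j}, \tag{4.2}$$
*where the $P_j$ are polynomials over $\kappa$ and the $\phi_j$ are invariant regular functions. If $\deg F_i=1$, then $\xi_{F_i}^p$ has an expression of the same kind in which the first sum is absent.*

**Proof.** Let $f=H$ and $r=2$, or let $f=F_i$ with $\deg F_i=1$ and $r=1$. The derivation $\xi_f$ is $G$-invariant, annihilates $\mu$ and $F$, and commutes with all the $\xi_{F_j}$. Its $p$-th power has the same properties. Hence on $Y^\circ$
$$\xi_f^p=\sum_j\phi_j\,\xi_{F_j} \tag{4.3}$$
for unique regular functions $\phi_j$. By uniqueness these are $G$-invariant and are annihilated by all the $\xi_{F_l}$. So by Lemma 4.1 their restrictions to $V\cap Y^\circ$ satisfy (3.2).

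Grade functions, forms and vector fields on $Y$ by the dilations of the fibers. Then $\omega$ has degree $1$, and $\xi_f$ raises degrees by at most $r-1$. Therefore $\xi_f^p$ raises degrees by at most $p(r-1)$. Thus the regular 1-form $\eta=\omega(\,\cdot\,,\xi_f^p)$ on $Y$ has degree at most $p(r-1)+1$.

By (4.3), $\eta=\sum\phi_j\,dF_j$. Pull this equation back to $V$ and apply Lemma 3.1. We find that $\phi_j|V$ is a polynomial, and that it is either zero or satisfies
$$\deg\phi_j\le p(r-1)+1-\deg F_j. \tag{4.4}$$

Suppose $\deg F_j\ge2$. If $r=1$, the right side of (4.4) is negative, so $\phi_j|V=0$. If $r=2$, it is at most $p-1$, so $\phi_j|V=P_j(F)$ by Proposition 3.2. These equalities extend from $V\cap Y^\circ$ to $Y^\circ$ by $G$-invariance. QED

**Theorem 4.3.** *Let $H$ be a $G$-invariant function of degree at most two on $T^*(G/K)$ which commutes with a complete regular family $F_1,\dots,F_m$. Then on every level variety $\xi_H$ has a linearization modulo the span of those $\xi_{F_j}$ for which $\deg F_j=1$.*

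**Proof.** Let $L$ be a level variety, and enlarge $S$ so that $L$ is defined over it. Let $\mathfrak x$ be the span of the $\xi_{F_j}|L$, and let $\mathfrak d$ be the span of those with $\deg F_j=1$. The functions $P_j(F)$ in (4.2) are constant on the reduction of $L$. Thus Proposition 4.2 gives (2.2), and Theorem 2.3 applies. QED

**4.3.** Now take $K=1$, and identify $Y$ with $G\times\mathfrak g^*$ by left translation. The invariant functions are the polynomials on $\mathfrak g^*$, and their Hamiltonian vector fields project to the corresponding ones on $\mathfrak g^*$.

At $(g,x)$ the space $\ker d\mu$ is identified with $\mathfrak g$. Under this identification $\xi_f$ corresponds to $df(x)$. The space (4.1) corresponds to the orthogonal of the $dF_j(x)$ for the form $x([\,\cdot\,,\cdot\,])$. So $(g,x)\in Y^\circ$ exactly when the $dF_j(x)$ are a basis of a maximal isotropic subspace. Hence completeness has the meaning given in §0.1, and $Y^\circ$ is the product of $G$ with the strongly regular set.

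**Theorem 4.4.** *Under the assumptions of Theorem 0.1, $\xi_H$ has a linearization modulo $\mathfrak d$ on every level variety $L\subset\mathfrak g^*$.*

**Proof.** At a strongly regular point the $\xi_{F_j}$ span a space of dimension $m-\operatorname{ind}\mathfrak g=\dim\mathfrak g-m$. This is the tangent space to the level variety. The identities of Proposition 4.2 project to the strongly regular set and give (2.2) on $L$. Now apply Theorem 2.3. QED

**Remark 4.5.** The Gelfand–Zeitlin family is regular. Let $x_i$ be the upper left $i\times i$ corner of $x\in M(n)$. By [KW1] the differentials are independent at $x$ when each $x_i$ is regular and the centralizers of $x_i$ in $M(i)$ and of $x_{i+1}$ in $M(i+1)$ meet in zero. The first condition fails in codimension three. Given the first, the second can fail only if neither the new row nor the new column of $x_{i+1}$ is cyclic for $x_i$. This has codimension two.

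Regularity of the argument shift families, with regular shift, is established in [PY, §§3, 4] for reductive Lie algebras, their Takiff algebras and several other classes.

## 5. Weighted systems and polynomial potentials

**5.1.** The argument needs neither a group nor a symplectic form. Give the coordinates of $\mathbb C^N$ positive integer weights, the least being $\delta$. Let $N=m+n$. Let $F_1,\dots,F_m$ be polynomials, and let $X_1,\dots,X_n$ be commuting polynomial vector fields which annihilate them.

Assume that the $F_j$ form a regular family and that the $X_i$ are regular, both in the sense of §3.1. A level variety is now a component of a fiber of $F$ on the open set where the $dF_j$ are independent and the $X_i$ are independent.

**Theorem 5.1.** *Let $v$ be a polynomial vector field which annihilates the $F_j$ and commutes with the $X_i$. Assume that $\deg v\le\delta$. Then on every level variety $v$ has a linearization modulo the span of those $X_i$ for which $\deg X_i\le0$.*

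**Proof.** Work over $\mathbb C$ or in a reduction. Let $w$ be any polynomial vector field which annihilates the $F_j$ and commutes with the $X_i$. Generically the $X_i$ span $\ker dF$. So Lemma 3.1 gives
$$w=\sum\phi_iX_i,\qquad \phi_i\in R,\qquad \deg\phi_i\le\deg w-\deg X_i\ \text{ if }\phi_i\ne0.$$
Since $w$ commutes with each $X_l$, one has $X_l\phi_i=0$. Hence $\phi_i$ satisfies (3.2).

Take first $w=v$ over $\mathbb C$. Proposition 3.2 shows that $v$ is a constant combination of the $X_i$ on each level variety.

Take next $w=v^p$, so that $\deg w\le p\delta$. If $\deg X_i>0$, then $\deg\phi_i<p\delta$, and $\phi_i\in\kappa[F]$ by Proposition 3.2.

Take finally $w=X_l^p$, where $\deg X_l\le0$. Then $\deg w\le0$, so $\phi_i=0$ whenever $\deg X_i>0$.

Thus (2.2) holds on every level variety, and Theorem 2.3 applies. QED

**Corollary 5.2.** *Let $H=\frac12\sum y_i^2+U(q_1,\dots,q_n)$, where $U$ is a polynomial of degree at most four. Give $q_i$ weight $1$ and the momentum $y_i$ weight $2$. Assume that $H$ has a regular family of $n$ commuting polynomial integrals $F_j$. Then on every level variety $\xi_H$ has a linearization modulo the span of those $\xi_{F_j}$ for which $\deg F_j\le3$.*

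**Proof.** Here $\delta=1$ and $\deg\xi_H=1$. The leading component of $\xi_{F_j}$ is $\xi_{\bar F_j}$, of degree $\deg F_j-3$. Hence the fields $X_j=\xi_{F_j}$ are regular, and Theorem 5.1 applies. QED

The excluded integrals are at most linear in the momenta.

## 6. The branching of solutions

**6.1.** Suppose that the space $\mathfrak d$ modulo which we linearize is zero. Then the linearizations control all solutions, including those which lie on no level variety.

**Theorem 6.1.** *In the situation of Theorem 4.3, 4.4 or 5.1, assume that $\mathfrak d=0$. Then there is an integer $e$ such that the analytic continuation of any solution takes at most $e$ values at any time.*

**Proof.** Let $k\subset\mathbb C$ be a countable algebraically closed field over which the system is defined. Call a point of the phase space general if it lies on no proper subvariety defined over $k$. The general points are dense in the Euclidean topology, and $\operatorname{Aut}(\mathbb C/k)$ permutes them transitively.

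Let $L$ be the level variety through a general point. Its linearization $\psi$ is unramified, so the fibers of $\psi$ have at most $e$ points for some $e$. By conjugation the same $e$ serves for every general point.

The flow preserves the integrals and the independence conditions defining $L$. So every continuation of a solution starting in $L$ stays in $L$. By (2.7) its values at a given time lie in one fiber of $\psi$. This proves the assertion for general initial points.

Suppose that some solution took $e+1$ distinct values at one time, along $e+1$ paths. By continuous dependence on initial conditions, so would all nearby solutions. Some of these start at general points, which is a contradiction. QED

Let $v=\xi_H$ on $\mathfrak g^*$, where $H$ is homogeneous of degree two. If $v(c)=-c$, then $x=c/t$ is a solution. The eigenvalues of $1+dv(c)$ are its *Kovalevskaya exponents*.

**Corollary 6.2.** *Assume that $H$ commutes with a complete regular family for which $\mathfrak d=0$. Then for every such $c$ the operator $1+dv(c)$ is diagonalizable and its eigenvalues are rational.*

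**Proof.** Continuing solutions from $t=1$ once around $t=0$ defines a germ $M$ of biholomorphism fixing $c$. The variational equation along $c/t$ is $t\dot u=dv(c)u$. So the differential of $M$ at $c$ is $\exp(2\pi i\,dv(c))$.

By Theorem 6.1, every point near $c$ is fixed by one of $M,\dots,M^e$. A neighborhood of $c$ is not a finite union of proper analytic subsets, so one of these germs is the identity. Hence $\exp(2\pi i\,dv(c))$ has finite order. QED

**6.2.** We end with four examples which mark the limits of the theorems.

**Remark 6.3** (the degree). Let $H=y^2-q^5$, with weights $2$ for $q$ and $5$ for $y$. All the assumptions of Theorem 5.1 hold with $F_1=H$ and $X_1=v=\xi_H$, except that $\deg v=3>\delta$.

On the curve $H=1$ the form $\alpha$ is a multiple of $dq/y$. Its group of periods is nonzero and is stable under multiplication by $e^{2\pi i/5}$, so it has rank four. If there were a linearization, then by Proposition 2.4(2) the periods would lie in the period lattice of a one-dimensional group. Hence there is none.

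**Remark 6.4** (regularity). Let $\mathfrak g$ be the nilpotent Lie algebra with basis $y,x_0,\dots,x_5$ and nonzero brackets $[y,x_j]=jx_{j-1}$. Its generic coadjoint orbits have dimension two. So the quadratic Hamiltonian $H=y^2-x_0x_5$, together with five polynomial Casimir functions, forms a complete family.

On the orbit $x_j=q^j$ it is the Hamiltonian of Remark 6.3. The four periods remain independent over $\mathbb Q$ on very general nearby level curves. These curves therefore have no linearization. Thus the word "regular" cannot be removed from Theorem 0.1.

**Remark 6.5** (linear integrals). Let $G=SO(3)\times\mathbb C^\times$, with coordinates $x_1,x_2,x_3,\ell$ on $\mathfrak g^*$. Let
$$H=\tfrac12\sum a_ix_i^2+\lambda\,\ell x_3,$$
where the $a_i$ are distinct. The family $\ell,\ \sum x_i^2,\ H$ is complete. It is regular because its critical set is a cone which meets the hyperplane $\ell=0$ in three lines.

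When $\ell=0$, $x(t)$ is a motion of the Euler top, and the coordinate $z$ of $\mathbb C^\times$ satisfies $\dot z=\lambda x_3z$. For a generic motion $x_3$ has simple poles. So for generic $\lambda$ the function $z(t)$ is infinitely branched. Thus $\mathfrak d$ must be factored out in Theorem 4.3.

**Remark 6.6** (finite coverings). Let $G=SL(2)$ and $H=\frac12\sum a_ix_i^2$, with distinct $a_i$. Identify $\mathfrak g^*$ with $\mathfrak g$ and put $\Omega=dH(x)$. The equations on $T^*G$ are $\dot x=[x,\Omega]$ and $\dot g=g\Omega$.

For a nonzero solution $x=c/t$ one has $\Omega=\Omega_0/t$ with $[\Omega_0,c]=c$. So $\Omega_0$ has eigenvalues $\pm\frac12$, and $g=t^{\Omega_0}$ is two-valued. Thus one cannot in general take $e=1$ in Theorem 6.1, or require $\psi$ to be injective.
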